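\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{cons}[definition]{Construction}
\newtheorem{remark}[definition]{Remark}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem*{question}{Question}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\cont}{\mathrm{cont}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
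\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Sel}{Sel}

\begin{document}

\title[Zero-cycles and supersingular reduction]{Zero-cycles and Brauer groups of varieties with supersingular reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a variety with good reduction over a $p$-adic field, the Brauer group is known to detect zero-cycles away from $p$. We show that this fails at $p$. Suppose that the Witt vector cohomology $H^2(Y,W\cO_Y)$ of the special fiber is not finitely generated, as happens for supersingular K3 and abelian surfaces. Then over every sufficiently ramified extension there are zero-cycles which are orthogonal to the whole Brauer group and are not divisible by $p$. The number of independent such cycles grows at least linearly with the ramification index.

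As an application, for every elliptic curve $E$ over $\Q$ there are a number field and a prime $p$ for which Jannsen's integral cycle class map is not injective on the $p$-primary torsion of $\CH_0(E\times E)$. The cycles are detected by a reciprocity law for residues of differential forms on the special fiber.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Brauer--Manin pairing}
This paper concerns the Chow group of zero-cycles on a smooth projective variety $X$ of dimension $d$ over a $p$-adic field $K$. The principal invariants of such cycles come from the Brauer group. Evaluating a Brauer class at closed points and adding the local invariants gives the Brauer--Manin pairing
\[ \langle -,-\rangle\colon \CH_0(X)\times \Br(X)\longrightarrow \Q/\Z .\]

\begin{definition}
We write $N(X)\subset \CH_0(X)$ for the left kernel of this pairing.
\end{definition}

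By Poincar\'e and Tate duality, $N(X)$ is also the group of cycles whose classes in $H^{2d}(X,\Z/n(d))$ vanish for every $n$. For curves, nothing is lost in passing to cohomology.

\begin{theorem}[Lichtenbaum \cite{Lich}]
If $X$ is a curve, then $N(X)=0$.
\end{theorem}

In general $N(X)$ contains every class which is divisible by all integers, and the problem is whether it contains anything else. Parimala and Suresh \cite{PS} found a surface with bad reduction for which it does. In the case of good reduction, the work of Saito and Sato on one-cycles has the following consequence.

\begin{theorem}[{Saito--Sato \cite{SSfin}; Esnault--Wittenberg \cite[Examples 2.4(i)]{EW}}]\label{thm:EW}
If $X$ has a smooth projective model over $\cO_K$, then for every prime $\ell\neq p$ the cycle class map
\[ \varprojlim_n \CH_0(X)/\ell^n\longrightarrow H^{2d}(X,\Z_\ell(d)) \]
is injective. In particular, $N(X)$ maps to zero in $\CH_0(X)/\ell$.
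\end{theorem}

\begin{question}
Does Theorem \ref{thm:EW} remain true for $\ell=p$?
\end{question}

There are positive results at $p$ for surfaces of geometric genus zero \cite{Saito}, and for products of ordinary elliptic curves over a suitable finite extension \cite{GL}; see also \cite{RS, Yam}. The right kernel of the pairing is determined in \cite{SSBr}. In the other direction, \v{C}oupek, Gazaki and Marmora \cite{CGM} suspected that the cycle class map \emph{modulo $p$} is not injective for products of supersingular elliptic curves over highly ramified fields. The recent preprint \cite{NGS} gives products of elliptic curves with good reduction, one supersingular and one ordinary, for which injectivity modulo $p$ fails. Such a failure does not by itself answer the question, because a cycle which is invisible modulo $p$ may be visible modulo $p^n$; compare \cite[Remark 6.7]{EW}.

Our main result answers the question in the negative, for a class of varieties described by the special fiber alone. We denote by $k_L$ the residue field of a $p$-adic field $L$.

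\begin{thm}\label{thmA}
Let $\cX$ be a smooth projective $\cO_K$-scheme with geometrically connected generic fiber $X$ and special fiber $Y$. Suppose that $H^2(Y,W\cO_Y)$ is not a finitely generated $\Z_p$-module. Then there is an integer $r\geq 1$, depending only on $Y$, such that for every finite extension $L/K$ one has
\[ \dim_{\F_p}\im\bigl(N(X_L)\to \CH_0(X_L)/p\bigr)\ \geq\ [k_L:\F_p]\left(\left\lceil \frac{e(L/K)}{2p^r}\right\rceil-1\right)-\dim_{\F_p}\Br(X_{\overline K})[p].\]
\end{thm}

The last term is finite and independent of $L$. Hence the $p$-adic cycle class map fails to be injective over \emph{every} sufficiently ramified extension, and its kernel is unbounded.

\subsection{Consequences}
The hypothesis of Theorem \ref{thmA} holds in several familiar cases.
\begin{enumerate}
\item It holds when $Y$ is a supersingular K3 surface \cite[II.7.2]{Ill}, for instance for the Fermat quartic over $\Q_p$ with $p\equiv 3 \bmod 4$. The phenomenon therefore occurs for simply connected surfaces.
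\item It holds when $Y$ is a supersingular abelian surface \cite[II.7.1]{Ill}. For a product of two supersingular elliptic curves one can take $r=1$ (Example \ref{ex:product}), and the last term is at most $4$. In this case $N(X_L)$ contains a cycle not divisible by $p$ whenever $e(L/K)>10p$.
\end{enumerate}

The method also gives information over number fields. Jannsen \cite{Jan} constructed cycle class maps with values in continuous \'etale cohomology. Over finitely generated fields these need not be injective on torsion, by work of Scavia--Suzuki \cite{ScSu}, Alexandrou--Schreieder \cite{AS} and Colliot-Th\'el\`ene--Scavia \cite{CTS}. The introduction of \cite{CTS} asks what happens for surfaces and threefolds over number fields. We find that injectivity fails already for products of elliptic curves.

\begin{thm}[Torsion cycles over number fields]\label{thmB}
Let $E$ and $E'$ be elliptic curves over a number field $F_0$, both with good supersingular reduction at some place above $p$, and let $X=E\times E'$. For every $n$ there is a finite extension $F/F_0$ such that the kernel of
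\[ \CH_0(X_F)\{p\}\longrightarrow H^4_{\cont}(X_F,\Z_p(2)) \]
contains $(\Z/p)^n$.
\end{thm}

Every elliptic curve $E$ over $\Q$ has infinitely many supersingular primes \cite{Elk}, so the theorem applies to $E\times E$. Multiplying by $\mathbb{P}^1$ gives threefolds on which injectivity fails in codimensions two and three.

To prove these results one needs invariants of zero-cycles which are not given by Brauer classes. We obtain them from sections of $\Omega^1_Y/B_r$, where $B_r$ is the sheaf of iterated boundaries (Definition \ref{def:Br}). Let $\varpi$ be a uniformizer of $K$. For a finite extension $M/K$, the ring $\cO_M/\varpi$ is a truncated power series ring of characteristic $p$, on which residues with small poles make sense. A point $x\in X(M)$ reduces to a point $\overline{x}\in Y(\cO_M/\varpi)$.

\begin{thm}[Reciprocity for truncated residues]\label{thmC}
Let $\cX$ be a smooth projective $\cO_K$-scheme with fibers $X$ and $Y$, and let $\gamma\in H^0(Y,\Omega^1_Y/B_r)$. Let $L/K$ be finite, and let $\mu\in\cO_L$ be a $p^r$-th power with $0<v(\mu)<v(\varpi)/2$. Then
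\[ x\longmapsto \Res_{L(x)}(\overline{x}^*\gamma;\mu) \]
induces a homomorphism $\chi_\mu\colon \CH_0(X_L)\to\F_p$.
\end{thm}

The symbol $\Res$ is defined in Construction \ref{cons:res}. When $d\gamma\neq0$, the number of independent characters $\chi_\mu$ grows with the ramification, and no nonzero combination of them is killed by a field extension. Only boundedly many of them can therefore come from Brauer classes.

Several ideas in the proof have earlier sources. Truncation to characteristic $p$ goes back to Krasner and Deligne \cite{Del}. Over a local field of characteristic $p$, the analog of $\chi_\mu$ is Schmid's formula for the invariant of a $p$-algebra \cite[XIV, \S5]{SerreLF}, and there the Brauer group of a supersingular surface has a continuous part \cite{Art, LS}. The restriction of cycles to thickenings of a fiber is studied in \cite[Lecture 6]{Blo} and \cite{Lud}. Bright and Newton \cite{BN} express the evaluation of wild Brauer classes through differential forms on the special fiber, and use a nonzero $2$-form to show that a class is transcendental; Proposition \ref{prop:nonzero} is an analog for our characters. The choice of auxiliary primes in Proposition \ref{prop:approx} follows the methods of Wiles \cite{Wiles} and Mazur--Rubin \cite{MR}.

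We prove only lower bounds. The results are compatible with the expected finiteness of $\CH_0(X_L)/p$ for each fixed $L$, and they say nothing when the ramification is small or when $H^2(Y,W\cO_Y)$ is finitely generated.

\subsection*{Conventions}
A $p$-adic field is a finite extension of $\Q_p$. We fix one such field $K$, with uniformizer $\varpi$ and residue field $k$, and write $v$ for the valuation on $\overline K$. Differential forms on $\F_p$-schemes are taken over $\F_p$, and sheaves of forms are Zariski sheaves. We write $A_0$ for the Chow group of zero-cycles of degree zero and $G\{p\}$ for the $p$-primary torsion of $G$. We identify $\F_p$ with $\frac1p\Z/\Z$. Galois cohomology with $p$-adic coefficients is continuous cohomology.

\section{Differential forms modulo iterated boundaries}

In this section we translate the hypothesis of Theorem \ref{thmA} into the existence of a differential form.

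\subsection{Reminders on the Cartier operator}

\begin{definition}\label{def:Br}
For an $\F_p$-algebra $A$ and $r\geq0$, let $B_r(A)\subset\Omega^1_A$ be the additive subgroup generated by the forms
\[ f^{p^j-1}df,\qquad f\in A,\quad 0\leq j<r. \]
For an $\F_p$-scheme $S$, let $B_r\subset \Omega^1_S$ be the subsheaf generated by these forms.
\end{definition}

These subgroups are functorial in $A$, so sections of $\Omega^1/B_r$ can be pulled back along any morphism. They consist of closed forms, so a section $\gamma$ of $\Omega^1/B_r$ has a well-defined derivative $d\gamma$ in $\Omega^2$.

Let $Y$ be smooth over $k$, and let $Z\Omega^1_Y$ be the sheaf of closed $1$-forms. The Cartier operator $C$ is an isomorphism $Z\Omega^1_Y/B_1\simeq\Omega^1_Y$, and it sends $f^{p^j-1}df$ to $f^{p^{j-1}-1}df$ for $j\geq 1$. It therefore induces isomorphisms of abelian sheaves
\begin{equation}\label{eq:cartier}
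Z\Omega^1_Y/B_r\simeq \Omega^1_Y/B_{r-1}\qquad (r\geq1).
\end{equation}
We also use Serre's exact sequence (\cite[\S7]{SerreTop}, \cite[I.3.11]{Ill})
\begin{equation}\label{eq:serre}
0\longrightarrow W_r\cO_Y\xrightarrow{\ F\ }W_r\cO_Y\longrightarrow B_r\longrightarrow0,
\end{equation}
whose last map is $(f_0,\dots,f_{r-1})\mapsto\sum_i f_i^{p^{r-1-i}-1}df_i$.

\subsection{Existence of forms which are not closed}
The link between the groups $H^1(Y,B_r)$ and the formal Brauer group appears in \cite{vdGK}. We need the following form of it.

\begin{proposition}\label{prop:gamma}
Let $Y$ be smooth and proper over the finite field $k$. If $H^2(Y,W\cO_Y)$ is not finitely generated over $\Z_p$, then there are $r\geq1$ and $\gamma\in H^0(Y,\Omega^1_Y/B_r)$ with $d\gamma\neq0$.
\end{proposition}

\begin{proof}
Suppose that $d\gamma=0$ for all $r$ and all $\gamma$. By \eqref{eq:cartier},
\[ H^0(Y,\Omega^1_Y/B_r)=H^0(Y,Z\Omega^1_Y/B_r)\simeq H^0(Y,\Omega^1_Y/B_{r-1}),\]
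so all these groups have the same order as the finite group $H^0(Y,\Omega^1_Y)$. The exact sequence
\[ H^0(Y,\Omega^1_Y/B_r)\to H^1(Y,B_r)\to H^1(Y,\Omega^1_Y) \]
shows that the order of $H^1(Y,B_r)$ is bounded independently of $r$.

Put $H_r=H^2(Y,W_r\cO_Y)$, a finite group. By \eqref{eq:serre} the kernel of $F$ on $H_r$ has bounded order, and hence so does its cokernel. The endomorphism $V$ of $H_r$ factors as $H_r\to H_{r-1}\to H_r$, and the cokernels of these two maps embed in $H^3(Y,\cO_Y)$ and $H^2(Y,\cO_Y)$ respectively. Since $p=FV$, the order of $H_r/p$ is bounded. Thus the groups $H_r$ and all their subgroups are generated by a bounded number of elements. It follows that $H^2(Y,W\cO_Y)=\varprojlim H_r$ is finitely generated over $\Z_p$.
\end{proof}

\begin{example}\label{ex:product}
Let $Y$ be a product of two supersingular elliptic curves, with nonzero invariant differentials $\omega$ and $\omega'$. Both are killed by $C$, so locally $\omega=df$ and $\omega'=dg$. The function $f$ is unique up to adding a $p$-th power $a^p$, and $a^p\omega'=d(a^pg)$. Hence the forms $f\omega'$ glue to a section $\gamma$ of $\Omega^1_Y/B_1$. Its derivative $\omega\wedge\omega'$ vanishes nowhere.
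\end{example}

\section{Truncated residues}

This section is devoted to Theorem \ref{thmC}. Fix $r\geq 1$. For a finite extension $M/K$, call $\mu\in\cO_M$ \emph{admissible} if $\mu=\nu^{p^r}$ for some $\nu\in\cO_M$ and $0<v(\mu)<v(\varpi)/2$. An admissible element stays admissible in any finite extension.

\subsection{Residues in one and two variables}
Let $\kappa$ be a finite field of characteristic $p$. The residue of a $1$-form on $\kappa((t))$ is its coefficient of $\dlog t$. The residue of a $2$-form on $\kappa((u))((s))$ is its coefficient of $\dlog u\wedge\dlog s$. There is no need to distinguish continuous differentials here, as $\{t\}$ and $\{u,s\}$ are $p$-bases. We use two classical facts.
\begin{enumerate}
\item A substitution $t\mapsto\phi(t)$, with $\phi$ of order $e\geq1$, multiplies the residue of a $1$-form by $e$.
\item The residue of a $2$-form is invariant under a change of local parameters, that is, under a substitution $(u,s)\mapsto(U,S)$, where $S$ is a uniformizer of $\kappa((u))[[s]]$ and $U\in\kappa((u))[[s]]$ reduces to a uniformizer of $\kappa((u))$. This is due to Parshin \cite[\S1]{Par}; see also \cite[\S2.4]{Yek}.
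\end{enumerate}

\begin{lemma}\label{lem:killB}
If $\beta\in B_r(\kappa((t)))$ and $\nu\in\kappa((t))^\times$, then $\res(\beta/\nu^{p^r})=0$. If $\beta\in B_r(\kappa((u))((s)))$ and $\nu,h\in\kappa((u))((s))^\times$, then $\res(\dlog h\wedge\beta/\nu^{p^r})=0$.
\end{lemma}

\begin{proof}
We may assume that $\beta=f^{p^j-1}df$ with $j<r$. Then $\beta/\nu^{p^r}=g^{p^j-1}dg$, where $g=f/\nu^{p^{r-j}}$. In both cases the form in question is therefore killed by $C^{j+1}$. On forms of top degree one has $\res(\eta)=\res(C\eta)^p$, and the lemma follows.
\end{proof}

\begin{cons}\label{cons:res}
Let $M/K$ be finite, let $\mu=\nu^{p^r}\in\cO_M$ be admissible, and put $R_M=\cO_M/\varpi$. This is an Artinian local $\F_p$-algebra with a unique coefficient field $k_M$. Choose a surjection of $k_M$-algebras $k_M[[t]]\to R_M$. For $\omega\in\Omega^1_{R_M}/B_r(R_M)$, choose lifts $\widetilde\omega$ and $\widetilde\nu$ to $k_M[[t]]$, and set
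\[ \Res_M(\omega;\mu)=\Tr_{k_M/\F_p}\res\bigl(\widetilde\omega/\widetilde\nu^{\,p^r}\bigr)\in\F_p. \]
\end{cons}

\begin{lemma}\label{lem:res}
The element $\Res_M(\omega;\mu)$ does not depend on the choices. For a finite extension $M'/M$ one has
\[ \Res_{M'}(\omega;\mu)=[M':M]\Res_M(\omega;\mu).\]
\end{lemma}

\begin{proof}
Let $e=e(M/K)$ and let $m$ be the order of $\mu$ in $M$, so that $0<2m<e$. The kernel of $k_M[[t]]\to R_M$ is $(t^e)$. The form $\widetilde\omega$ is well defined modulo $B_r$ and $t^{e-1}k_M[[t]]dt$, and $\widetilde\nu^{-p^r}$ is well defined modulo $t^{e-2m}k_M[[t]]$. By Lemma \ref{lem:killB}, none of these ambiguities affects the residue.

Now choose surjections for $M$ and for $M'$. The map $R_M\to R_{M'}$ lifts to a substitution $k_M[[t]]\to k_{M'}[[t']]$. Since $e\geq2$, the image of $t$ has order $e(M'/M)$. The substitution multiplies the residue by $e(M'/M)$, and the trace contributes the factor $[k_{M'}:k_M]$. This proves the formula. The case $M'=M$ shows independence of the surjection.
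\end{proof}

Let $\cX$, $\gamma$, $L$ and $\mu$ be as in Theorem \ref{thmC}. For a finite extension $M/L$, a point $x\in X(M)$ extends to $\cX(\cO_M)$ and reduces to $\overline x\in Y(R_M)$. We define $\chi_\mu$ on the group of zero-cycles of $X_L$ by the formula in Theorem \ref{thmC}. Lemma \ref{lem:res} gives
\begin{equation}\label{eq:push}
\chi_\mu\bigl(x_*[\Spec M]\bigr)=\Res_M(\overline x^*\gamma;\mu)\qquad\text{for all } x\in X(M).
\end{equation}

\subsection{The reciprocity law}
Let $C$ be a connected smooth projective curve over $L$ with a morphism to $X_L$, and let $h\in L(C)^\times$. In view of \eqref{eq:push}, Theorem \ref{thmC} amounts to the identity
\begin{equation}\label{eq:recip}
\sum_{x\in C}\ord_x(h)\,\Res_{L(x)}(\overline x^*\gamma;\mu)=0.
\end{equation}

By resolution of singularities in dimension two \cite{Lip}, \cite[\S9.2]{Liu}, there is a regular proper flat model $\cC$ of $C$ over $\cO_L$, mapping to $\cX$, on which the support of $\operatorname{div}(h)$ and the reduced special fiber together form a strict normal crossings divisor. Let $Z\subset\cC$ be the divisor $\varpi=0$. It is a $k$-scheme mapping to $Y$, and we denote the pullback of $\gamma$ to $Z$ by $\gamma$ again. The idea is to treat $Z$ as if it lay on a surface of characteristic $p$.

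Let $D$ be an irreducible component of $Z_{\mathrm{red}}$, with function field $k(D)$. Put $N=\ord_D(\varpi)$ and $m=\ord_D(\mu)$, so that $0<2m<N$. Let $A_D$ be the local ring of $Z$ at the generic point of $D$. For a closed point $y\in D$ with residue field $\kappa$, let $A_{y,D}$ be the localization of $\widehat{\cO}_{Z,y}$ at the prime of $D$. Both rings are Artinian of length $N$ with principal maximal ideal. The second is an $A_D$-algebra and a $\kappa$-algebra, and its residue field is the completion $k(D)_y$.

A \emph{chart} of $A_{y,D}$ is a surjection of $\kappa$-algebras $\kappa((u))[[s]]\to A_{y,D}$ which induces an isomorphism of valued fields $\kappa((u))\simeq k(D)_y$. Charts can be obtained as follows. Choose regular parameters $u,s$ of $\cO_{\cC,y}$ such that $s$ defines $D$ and $\varpi$ is a unit times $s^Nu^{N'}$. Comparing associated graded rings shows that
\begin{equation}\label{eq:localchart}
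\widehat{\cO}_{Z,y}=\kappa[[u,s]]/(s^Nu^{N'}),
\end{equation}
and localizing gives a chart.

\begin{lemma}\label{lem:charts}
\leavevmode
\begin{enumerate}
\item Any two charts of $A_{y,D}$ differ by a change of local parameters.
\item There is a surjection $k(D)[[s]]\to A_D$ which, for every closed point $y\in D$, extends to a chart $k(D)_y[[s]]\to A_{y,D}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q\geq N$ be a power of $p$. Elements of $A_{y,D}$ with the same residue have the same $q$-th power. Hence, if $\Phi$ is a field with $\Phi=\Phi^q[u]$, a homomorphism $\Phi\to A_{y,D}$ is determined by its reduction modulo the maximal ideal and by the image of $u$.

For (1), lift the images of $u$ and $s$ under the second chart to elements $U$ and $S$ through the first. As $N\geq2$, these are local parameters. The substitution $(u,s)\mapsto(U,S)$ followed by the first chart equals the second chart, by the preceding remark with $\Phi=\kappa((u))$.

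For (2), Cohen's theorem gives $A_D\simeq k(D)[[s]]/(s^N)$. Let $u\in k(D)$ be a uniformizer at $y$, so that $k(D)_y=\kappa((u))$. By substitution in any chart, there is a $\kappa$-algebra section $\kappa((u))\to A_{y,D}$ of the residue map which sends $u$ to its image under $k(D)\to A_D\to A_{y,D}$. It extends this composite, by the same remark with $\Phi=k(D)$.
\end{proof}

\begin{cons}\label{cons:rho}
Write $h=\epsilon\pi^a$, with $\epsilon$ a unit and $\pi$ a uniformizer of the local ring of $\cC$ along $D$. Choose a chart of $A_{y,D}$. Lift through it the images of $\epsilon$, $\pi$, $\nu$, and of a form representing $\gamma$. Put $\widetilde h=\widetilde\epsilon\,\widetilde\pi^a$ and
\[ \Theta=\dlog\widetilde h\wedge\widetilde\gamma\,/\,\widetilde\nu^{\,p^r},\qquad \rho_{y,D}=\Tr_{\kappa/\F_p}\res(\Theta). \]
\end{cons}

\begin{lemma}
The element $\rho_{y,D}$ does not depend on the choices.
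\end{lemma}

\begin{proof}
Fix the chart, and put $\cO=\kappa((u))[[s]]$ and $\Omega_{\log}=\cO\,du\oplus\cO\dlog s$. The element $\widetilde h$ is well defined up to a factor in $1+s^{N-1}\cO$, whatever the choice of $\pi$. Thus $\dlog\widetilde h\in\Omega_{\log}$ is well defined modulo $s^{N-1}\Omega_{\log}$. The form $\widetilde\gamma\in\Omega_{\log}$ is well defined modulo $s^N\Omega_{\log}$ and $B_r(\cO)$. Finally $\widetilde\nu^{-p^r}\in s^{-m}\cO$ is well defined modulo $s^{N-2m}\cO$.

The ambiguity from $B_r$ is harmless by Lemma \ref{lem:killB}. Since $0<2m<N$, the other ambiguities change $\Theta$ by an element of $s\cO\,du\wedge\dlog s$, which has residue zero. Independence of the chart follows from Lemma \ref{lem:charts}(1) and the invariance of the residue.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
We add up the $\rho_{y,D}$ in two ways.

First fix $D$ and use the charts of Lemma \ref{lem:charts}(2). All lifts can be taken over $k(D)[[s]]$, independently of $y$. Then $\Theta=\sum_i s^i\omega_i\wedge\dlog s$ with $\omega_i\in\Omega^1_{k(D)}$, and $\rho_{y,D}=\Tr\res_y(\omega_0)$. Hence almost all $\rho_{y,D}$ vanish, and the residue theorem on $D$ gives
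\[ \sum_{y\in D}\rho_{y,D}=0. \]

Next fix $y$. Choose $u,s$ as in \eqref{eq:localchart} so that, in addition, $h=\epsilon_yu^bs^a$ with $\epsilon_y$ a unit at $y$. The element $\nu$ is also a unit times a monomial. Lift the two units, and a form representing $\gamma$ at $y$, to $\kappa[[u,s]]$. This yields a single form
\[ \Theta=\Bigl(\sum_{i,j\gg-\infty}c_{ij}u^is^j\Bigr)\dlog u\wedge\dlog s \]
which computes $\rho_{y,D}$ for each component $D$ through $y$.

If two components pass through $y$, they are $s=0$ and $u=0$. Their contributions are $\Tr(c_{00})$ and $-\Tr(c_{00})$, which cancel. If only $D=\{s=0\}$ passes through $y$, then $\widetilde\nu$ is a unit times a power of $s$. The only pole of $\Theta$ along $u=0$ comes from the term $b\dlog u$ of $\dlog\widetilde h$, and so
\[ \rho_{y,D}=b\,\Tr\res\bigl((\widetilde\gamma/\widetilde\nu^{\,p^r})|_{u=0}\bigr). \]
If $b\neq0$, then $u=0$ is the closure of a point $x\in C$ with $\ord_x(h)=b$, and $\cO_{\cC,y}/(u)=\cO_{L(x)}$. The right side is then $\ord_x(h)\Res_{L(x)}(\overline x^*\gamma;\mu)$. By the normal crossings condition, each zero or pole of $h$ on $C$ arises in this way from exactly one $y$.

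The left side of \eqref{eq:recip} is thus $\sum_{y,D}\rho_{y,D}$, which is zero.
\end{proof}

\section{The left kernel of the Brauer--Manin pairing}

Let $\cX$ be as in Theorem \ref{thmA}. By Proposition \ref{prop:gamma} we may fix $r\geq1$ and $\gamma\in H^0(Y,\Omega^1_Y/B_r)$ with $d\gamma\neq0$. The existence of $\gamma$ is all that we use.

\subsection{Characters which survive every field extension}
Let $L/K$ be finite. Choose a uniformizer $\pi_L$, and units $c_i\in\cO_L$ lifting a basis of $k_L$ over $\F_p$. The elements
\[ \mu_{ij}=(c_i^{-1}\pi_L^j)^{p^r},\qquad 0<j<e(L/K)/2p^r, \]
are admissible. Let $V_L\subset\Hom(A_0(X_L),\F_p)$ be the span of the characters $\chi_{\mu_{ij}}$.

\begin{proposition}\label{prop:nonzero}
Let $\chi=\sum n_{ij}\chi_{\mu_{ij}}$, where the $n_{ij}\in\F_p$ are not all zero. For every finite extension $M/L$, the character $\chi$ is nonzero on the image of $A_0(X_M)\to A_0(X_L)$. In particular,
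\[ \dim V_L=[k_L:\F_p]\bigl(\lceil e(L/K)/2p^r\rceil-1\bigr). \]
\end{proposition}

\begin{proof}
We may enlarge $M$, and so assume that there is a point $y\in Y(k_M)$ at which $d\gamma$ does not vanish. Choose formal coordinates $z_1,\dots,z_d$ on $Y_{k_M}$ at $y$, and represent $\gamma$ by $\sum\gamma_n\,dz_n$. After renumbering,
\[ \delta=(\partial_1\gamma_2-\partial_2\gamma_1)(0)\neq0. \]

Choose a surjection $k_M[[t]]\to R_M$ and lifts $\widetilde\mu_{ij}$ as in Construction \ref{cons:res}, and put $\lambda=\sum n_{ij}/\widetilde\mu_{ij}$. By \eqref{eq:push}, the value of $\chi$ on the pushforward of $x\in X(M)$ is $\Tr\res(\lambda\,\overline x^*\gamma)$. Let $j_0$ be the largest $j$ for which some $n_{ij}$ is nonzero. Since the residues of the $c_i$ are linearly independent, we have
\[ \lambda=\lambda_0t^{-m}+\cdots,\qquad \lambda_0\neq0,\qquad m=p^rj_0\,e(M/L). \]
Note that $p$ divides $m$.

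For $a,b\in k_M$, consider the $R_M$-point $z=(at,bt^{m-1},0,\dots,0)$ of $Y$. As $\cX$ is smooth, it lifts to a point $x(a,b)\in X(M)$. Form the cycle
\[ \xi_a=[x(a,1)]-[x(a,0)]-[x(0,1)]+[x(0,0)]\in A_0(X_M). \]
In the corresponding alternating sum of pullbacks of $\gamma$, only the terms involving both $z_1$ and $z_2$ survive. The terms $z_1\,dz_2$ and $z_2\,dz_1$ pull back to $(m-1)at^m\dlog t$ and $at^m\dlog t$, and all the others have higher order. Since $m-1=-1$ in $k_M$, the sum is $(-\delta at^m+\cdots)\dlog t$. Thus $\chi$ takes the value $-\Tr(\delta\lambda_0a)$ on the pushforward of $\xi_a$, and this is nonzero for a suitable $a$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thmA}]
The group $\Br(X_L)[p]$ is a quotient of the finite group $H^2(X_L,\mu_p)$. Hence $H=\Hom(\Br(X_L)\{p\},\Q/\Z)$ is a finitely generated $\Z_p$-module. Consider the evaluation map
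\[ \theta\colon A_0(X_L)\longrightarrow H\oplus V_L^\vee, \]
and let $I$ be its image.

Every element of $A_0(X_L)$ comes from $\Pic^0(C)$ for some smooth geometrically connected curve $C\subset X_L$, by the Bertini theorem of \cite{KA}. The group $\Pic^0(C)$ has finite index in the group of $L$-points of the Jacobian. By \cite{Mat}, it is the product of a finitely generated $\Z_p$-module and a finite group of order prime to $p$. The map $\theta$ kills the second factor. On the first factor it is automatically $\Z_p$-linear, and this factor is orthogonal to all Brauer classes of order prime to $p$. It follows that $I$ is a $\Z_p$-submodule, and that
\[ \theta(N(X_L))=I\cap V_L^\vee. \]
Here $N(X_L)\subset A_0(X_L)$, as one sees by pairing with $\Br(L)$.

By Pontryagin duality, the annihilator of $I\cap V_L^\vee$ in $V_L$ is the subspace $V'$ of characters of the form $\langle-,\alpha\rangle$ with $\alpha\in\Br(X_L)\{p\}$. Let $G\subset\Br(X_L)\{p\}$ be the group of those $\alpha$ for which $\langle-,\alpha\rangle$ lies in $V_L$. It surjects onto $V'$. If $\alpha\in G$ vanishes in $\Br(X_{\overline K})$, then it vanishes over a finite extension $M$, and by the projection formula $\langle-,\alpha\rangle$ kills the image of $A_0(X_M)$. By Proposition \ref{prop:nonzero}, $\alpha$ maps to zero in $V'$. Thus $V'$ is a quotient of a subgroup of $\Br(X_{\overline K})\{p\}$, which we may take to be finite. Consequently
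\[ \dim V'\leq\dim\Br(X_{\overline K})[p]. \]

The image of $N(X_L)$ in $V_L^\vee$ has dimension $\dim V_L-\dim V'$. The characters $\chi_\mu$ are defined on $\CH_0(X_L)/p$, so the theorem follows from Proposition \ref{prop:nonzero}.
\end{proof}

\section{Torsion cycles over number fields}

In this section we prove Theorem \ref{thmB}. There are two further steps: replacing the local cycles by torsion cycles, and killing their classes over a number field.

\subsection{Symbols are torsion modulo $p$}
Let $X=E\times E'$ be a product of elliptic curves over a field. For rational points $P$ of $E$ and $Q$ of $E'$, put
\[ \{P,Q\}=([P]-[0])\times([Q]-[0])\in A_0(X), \]
as in \cite{RS}. This symbol is additive in $P$ and in $Q$. Let $\Pi$ be the product of the projectors $\Delta-[0\times E]-[E\times0]$ and $\Delta-[0\times E']-[E'\times0]$. It sends $[(P,Q)]$ to $\{P,Q\}$, and it fixes symbols.

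\begin{lemma}\label{lem:torsion}
Over a $p$-adic field $L$, every symbol lies in $\CH_0(X)_{\mathrm{tors}}+p\,\CH_0(X)$.
\end{lemma}

\begin{proof}
The $p$-adic completion of a torsion-free abelian group is the completion of a free one. An element outside $\CH_0(X)_{\mathrm{tors}}+p\,\CH_0(X)$ is therefore detected by a homomorphism $\phi\colon\CH_0(X)\to\Z_p$. We show that every such $\phi$ kills symbols.

For an abelian variety $A$ over $L$, every homomorphism $A(L)\to\Z_p$ is a $\Q_p$-linear function of the logarithm. Identify the Lie algebras of $E$ and $E'$ with $L$ by means of invariant differentials $\omega$ and $\omega'$. Then
\[ \phi(\{P,Q\})=\sum_{\sigma,\tau}\beta_{\sigma\tau}\,\sigma(\log P)\,\tau(\log Q), \]
where $\sigma$ and $\tau$ run over the $\Q_p$-embeddings of $L$ in $\overline{\Q}_p$, and $\beta_{\sigma\tau}\in\overline\Q_p$.

Choose a smooth hyperplane section $C\subset X$ through the origin $o$, and a local parameter $t$ on $C$ at $o$. By the Lefschetz theorem, $\omega$ and $\omega'$ restrict to linearly independent forms on $C$. Let $u,w\in tL[[t]]$ be their primitives. For $c=(P,Q)\in C(L)$ we have $\{P,Q\}=\Pi([c]-[o])$. Thus $\phi(\{P,Q\})$ is a $\Q_p$-linear function of the logarithm of $[c]-[o]$ in the Jacobian of $C$. Letting $c$ vary near $o$, and using that the functions $t_\sigma=\sigma(t)$ are independent coordinates, we obtain an identity of power series
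\[ \sum_{\sigma,\tau}\beta_{\sigma\tau}\,u^\sigma(t_\sigma)\,w^\tau(t_\tau)=\sum_\sigma I_\sigma(t_\sigma). \]
Here $I_\sigma$ has no constant term, and $dI_\sigma$ is a regular $1$-form on the curve $C^\sigma$ over $\overline\Q_p$.

For $\sigma\neq\tau$, the terms involving both $t_\sigma$ and $t_\tau$ give
\[ \beta_{\sigma\tau}u^\sigma(t_\sigma)w^\tau(t_\tau)+\beta_{\tau\sigma}w^\sigma(t_\sigma)u^\tau(t_\tau)=0.\]
As $u$ and $w$ are linearly independent, $\beta_{\sigma\tau}=0$.

Suppose that $\beta_{\sigma\sigma}\neq0$, and drop $\sigma$ from the notation. The rational function $g=dw/du$ on $C$ is not constant. The terms involving only $t_\sigma$ show that $d(uw)/du=ug+w$ is a rational function. Differentiating once more shows that $u\,dg/du+2g$ is rational, and hence so is $u$. This is impossible, since a nonzero regular form on a proper curve of characteristic zero is not exact.
\end{proof}

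\subsection{Approximation in $p$-adic Galois cohomology}
We use the Poitou--Tate sequence and the Greenberg--Wiles formula; see \cite[(8.6.10), (8.7.9)]{NSW}, and \cite[\S2.3]{MR} for $p$-adic coefficients.

\begin{proposition}\label{prop:approx}
Let $F$ be a number field containing $\mu_{p^2}$, and let $w$ be a finite place of $F$. Let $T$ be a finite free $\Z_p$-module with a continuous action of the absolute Galois group of $F$, unramified almost everywhere and trivial on $T/p^2$. Then there are a finite extension $F'/F$ and a place $w'$ above $w$ with $F'_{w'}=F_w$, such that
\[ H^1(F',T)\longrightarrow H^1(F_w,T) \]
is surjective.
\end{proposition}

\begin{proof}
Let $n$ be the rank of $T$, and put $W=\Hom(T,\mu_{p^\infty})$. Let $S$ be a finite set of finite places containing $w$, the places above $p$, and the places where $T$ is ramified. For $u\in S\setminus\{w\}$, the kernel of
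\[ H^1(F_u,\F_p)\otimes W[p]=H^1(F_u,W[p])\longrightarrow H^1(F_u,W) \]
is $H^0(F_u,W)/p$, of dimension at most $n$. It is therefore contained in $\Lambda_u\otimes W[p]$ for some subspace $\Lambda_u\subset H^1(F_u,\F_p)$ of dimension at most $n^2$. Put $\Lambda_w=H^1(F_w,\F_p)$, and let $\Lambda_u$ be the unramified line for finite $u\notin S$. These local conditions define a Selmer group $\Sel\subset H^1(F,\F_p)$ and a dual Selmer group $\Sel^\perp\subset H^1(F,\mu_p)$. As $F$ is totally imaginary, the Greenberg--Wiles formula reads
\begin{equation}\label{eq:GW}
\dim\Sel-\dim\Sel^\perp=\sum_{u\nmid\infty}(\dim\Lambda_u-1)-\tfrac12[F:\Q].
\end{equation}
By weak approximation and Krasner's lemma, $F$ has extensions of arbitrarily large degree in which $w$ has two places above it, one of degree one, and each other place of $S$ has a single place above it. Replacing $F$ by such an extension, and $w$ by the place of degree one, we may assume that \eqref{eq:GW} is at most zero.

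\emph{Step 1: killing the Selmer group.}
Suppose that $\Sel$ contains a nonzero class $\phi$. Then $\Sel^\perp$ contains a nonzero class $a$. By the Chebotarev theorem there is a place $q$, at which no condition has yet been imposed other than the unramified one, where $\phi$ and $a$ are both nonzero. Replace $\Lambda_q$ by the line spanned by a ramified character $\psi_q\in H^1(F_q,\F_p)$. By global reciprocity, a class in the new Selmer group is orthogonal to $a$ at $q$. It is thus unramified at $q$, and hence zero at $q$. The Selmer group has become strictly smaller, while \eqref{eq:GW} is unchanged. After doing this at a finite set $Q$ of places, we have $\Sel=0$.

\emph{Step 2: choosing a character.}
Let $U\subset F^\times/F^{\times p}$ be the finite group of classes whose valuations outside $S\cup Q$ are divisible by $p$. By Kummer theory and the Chebotarev theorem, there are a place $q_0\notin S\cup Q$ and a ramified character $\psi_{q_0}\in H^1(F_{q_0},\F_p)$ such that the sum of local pairings
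\[ \sum_{q\in Q\cup\{q_0\}}(\psi_q,a)_q \]
vanishes for all $a\in U$. The Poitou--Tate sequence then provides $\psi\in H^1(F,\F_p)$ which is zero at the places of $S$, equal to $\psi_q$ at each $q\in Q$, ramified at $q_0$, and unramified elsewhere. Since $\Sel=0$, the classes satisfying the conditions $\Lambda_u$ for all $u\neq q_0$ inject into the one-dimensional space $H^1(F_{q_0},\F_p)/\Lambda_{q_0}$. They are therefore exactly the multiples of $\psi$.

\emph{Step 3: twisting.}
Let $\zeta$ be a primitive $p$-th root of unity and $\cO=\Z_p[\zeta]$. Let $T_\psi=T\otimes_{\Z_p}\cO$, with the Galois action twisted by $\zeta^\psi$, and let $W_\psi=\Hom(T_\psi,\mu_{p^\infty})$. The $\cO$-module $W_\psi$ is divisible, and $W_\psi[\zeta-1]=W[p]$. The Galois group acts on $W_\psi[p^2]$ through $\zeta^{-\psi}$. Hence the connecting map of
\begin{equation}\label{eq:Wpsi}
0\longrightarrow W[p]\longrightarrow W_\psi\xrightarrow{\zeta-1}W_\psi\longrightarrow0
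\end{equation}
sends an element $x\in W[p]\subset H^0(F,W_\psi)$ to $-\psi\otimes x$.

Put $\Sigma=S\cup Q\cup\{q_0\}$, and let $G_\Sigma$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma$. We claim that a class $y\in H^1(G_\Sigma,W_\psi)$ which vanishes at all places of $\Sigma\setminus\{w\}$ is zero. We may assume that $y$ is killed by $\zeta-1$, so that it comes from some $\overline y\in H^1(G_\Sigma,\F_p)\otimes W[p]$.

At $u\in S\setminus\{w\}$ the character $\psi$ is trivial. A $\Z_p$-linear lift $\cO\to\Z_p$ of $\cO\to\F_p$ then exhibits $W[p]\to W_\psi$ as the inclusion $W[p]\to W$ followed by a split injection. Thus $\overline y_u\in\Lambda_u\otimes W[p]$. At $q\in Q$, inertia acts on $W_\psi$ through the nontrivial character $\zeta^{-\psi}$, so $H^0(F_q,W_\psi)=W[p]$. By \eqref{eq:Wpsi}, $\overline y_q\in\Lambda_q\otimes W[p]$. Step 2 now gives $\overline y\in\psi\otimes W[p]$. This lies in the image of the connecting map, so $y=0$.

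By Poitou--Tate duality, the claim implies that $H^1(G_\Sigma,T_\psi)\to H^1(F_w,T_\psi)$ is surjective. Let $F'$ be the cyclic extension cut out by $\psi$. The place $w$ splits in $F'$, and the surjection factors through
\[ H^1(F',T)\otimes\cO\longrightarrow H^1(F_w,T)\otimes\cO. \]
As $\cO$ is faithfully flat over $\Z_p$, the proposition follows.
\end{proof}

\subsection{The continuous cycle class map}

\begin{proof}[Proof of Theorem \ref{thmB}]
After enlarging $F_0$, we may assume that $E[p^2]$ and $E'[p^2]$ are rational, so that $\mu_{p^2}\subset F_0$. Let $K$ be the completion of $F_0$ at a place above $p$ where both curves have good supersingular reduction. Take $\gamma$ as in Example \ref{ex:product}, and choose $L/K$ with $\dim V_L\geq n+4$. Let $L^a$ be the algebraic closure of $F_0$ in $L$. It is a dense henselian subfield, with the same absolute Galois group as $L$.

We first construct torsion cycles over $L^a$. In the proof of Proposition \ref{prop:nonzero} we can take $M=L$, take $y$ to be the origin, and take $z_1$ and $z_2$ to be coordinates on the two factors. The cycles $\xi_a$ can then be chosen to be symbols. Hence symbols span $V_L^\vee$. The image of $\{P,Q\}$ in $V_L^\vee$ depends only on $P$ and $Q$ modulo $\varpi$, so symbols defined over $L^a$ already span.

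Let $z$ be such a symbol. By Lemma \ref{lem:torsion}, $z-pz'$ is torsion for some $z'\in\CH_0(X_L)$. The cycle $z'$ and this relation spread out to $\CH^2(X\times U)$, where $U$ is a smooth $L^a$-variety with an $L$-point. As $L^a$ is henselian and dense in $L$, the variety $U$ has an $L^a$-point. Specializing, we may assume that $z'$ is defined over $L^a$ and that $z-pz'$ is torsion in $\CH_0(X_{L^a})$. Applying $\Pi$ and taking the $p$-primary component does not change the image of this cycle in $V_L^\vee$. We thus obtain a number field $F$ with $F_0\subset F\subset L^a$, dense in $L$, and a finite $p$-group
\[ G\subset\Pi\,\CH_0(X_F) \]
which surjects onto $V_L^\vee$.

Put $T=T_pE\otimes T_pE'$. The projector $\Pi$ acts on the Hochschild--Serre spectral sequence for continuous cohomology \cite[\S3]{Jan}, compatibly with cycle classes. On the cohomology of $X_{\overline F}$ with coefficients in $\Z_p(2)$, it cuts out the summand $T$ of $H^2$. Hence
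\[ \Pi\,H^4_\cont(X_F,\Z_p(2))=H^2(F,T), \]
naturally in $F$, and the classes of the elements of $G$ lie in this group. Let $G_0$ be the kernel of $G\to H^2(F,T)\to H^2(L,T)$. By local duality, the $\Z_p$-module $H^2(L,T)$ is generated by four elements. The same is then true of $G/G_0$, so the image of $G_0$ in $V_L^\vee$ has dimension at least $n$.

Let $c\in H^2(F,T)$ be the class of an element of $G_0$. It is killed by some $p^s$, so it is the boundary of a class $x\in H^1(F,T/p^s)$. Since $c$ vanishes over $L$, the restriction of $x$ to $L$ lifts to $H^1(L,T)$. By Proposition \ref{prop:approx}, after enlarging $F$ inside $L^a$ this lift comes from $H^1(F,T)$. Subtracting its reduction from $x$ does not change $c$, so we may assume that $x$ vanishes over $L$. Then $x$ vanishes over $L^a$. As $T/p^s$ is finite, $x$ vanishes over a finite extension of $F$ inside $L^a$, and so does $c$.

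After finitely many such enlargements, every element of $G_0$ has trivial class in $H^4_\cont(X_F,\Z_p(2))$. The field $F$ is still contained in $L$. The image of $G_0$ in $\CH_0(X_F)$ is therefore a finite abelian $p$-group whose image in $V_L^\vee$ has dimension at least $n$, and so it contains $(\Z/p)^n$.
\end{proof}

\end{document}
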